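# Tight Hardness for the Advantage over Random in Maximum Acyclic Subgraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maximum Acyclic Subgraph asks for an ordering of the $N$ vertices of a directed graph in which as many arcs as possible point forward. A random ordering gets half of the arcs, and the *advantage* of an ordering is its excess over one half. In 2007, Charikar, Makarychev and Makarychev gave an $O(\log N)$-approximation for the maximum advantage. The strongest lower bound we know of excludes only constant factors, and it goes through Unique Games.

We show that the logarithm is necessary. Assuming Gap-ETH, no polynomial time algorithm achieves a ratio of $o(\log N)$, *even on unweighted tournaments*. The same reduction excludes $o(\log N/\log\log\log N)$ under ETH. It also excludes $(\log N)^{1-\gamma}$ for every $\gamma>0$, unless NP has quasi-polynomial time algorithms.

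The reduction builds on the dictatorship test of Deshpande, Tulsiani and Vishnoi for subspace approximation, which represents a label by the coefficients of a linear function. We extract such a coefficient vector from every dyadic interval of an ordering. A dictator gains a constant at each of logarithmically many scales, while spread-out coefficients gain only a geometric series.

**Keywords:** hardness of approximation, ordering problems, dictatorship tests

## 1 Introduction

Rankings are often built from pairwise comparisons, such as match results, votes or user preferences. The comparisons usually contain cycles, so one looks for the ranking that agrees with as many as possible. A ranking that ignores the data already agrees with half of them on average. It is therefore natural to measure a ranking by how much it improves on this baseline.

<u>MAS-Advantage</u>: Given a directed graph on $N$ vertices with nonnegative arc weights, find an ordering $\prec$ of the vertices that maximizes

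$$(\text{weight of forward arcs})-\tfrac12(\text{total weight}).$$

Without the second term this is the Maximum Acyclic Subgraph problem (MAS). The study of approximation relative to a random solution was developed by Håstad and Venkatesh [HV04]. The following is known about MAS.

1. **Algorithms.** Charikar, Makarychev and Makarychev [CMM07] gave a polynomial time $O(\log N)$-approximation for MAS-Advantage. They show that the maximum advantage is within $O(\log N)$ of a cut norm, and then apply the algorithm of Alon and Naor [AN06]. They also show that this comparison with the cut norm is tight, which leaves open whether a different algorithm can do better. See also the survey [KN12, Section 2.1.3].

2. **Hardness.**

   (a) *Direct NP-hardness.* MAS is NP-hard to approximate beyond $14/15$ [AMW15], and in fact beyond $2/3$ [BK19].

   (b) *Through Unique Games.* Guruswami, Håstad, Manokaran, Raghavendra and Charikar [GHMRC11] showed that it is Unique-Games-hard to beat $1/2$ for MAS. Hence the advantage is hard to approximate within any constant. A proof of the Unique Games Conjecture has recently been announced [Ope26], which makes this an NP-hardness result.

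3. **Tournaments.** On tournaments, the number of backward arcs is NP-hard to minimize [Alo06] but has a polynomial time approximation scheme [KS07]. The scheme gives no guarantee on the advantage when the advantage is small.

Thus the approximability of the advantage was known only to lie between "every constant" and $O(\log N)$. The reduction of [GHMRC11] uses long codes, whose length is exponential in the number of labels. This is an obstacle to obtaining a gap comparable to the logarithm of the instance size.

#### Our work

We close this gap under Gap-ETH, and nearly close it under weaker assumptions. For every sufficiently large $k$, we reduce gap 3-SAT with $n$ clauses to MAS-Advantage on a tournament with $2^{O(k\log(2+n/k))}$ vertices, with a multiplicative gap of $\Omega(k)$ (Theorem 5.7). Different choices of $k$ give the following bounds for polynomial time algorithms (Corollary 5.8).

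| Assumption | Ratio excluded |
|---|---|
| Gap-ETH | $o(\log N)$ |
| ETH | $o(\log N/\log\log\log N)$ |
| $\mathrm{NP}\not\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}(n)})$ | $(\log N)^{1-\gamma}$, for every $\gamma>0$ |
| $\mathrm{P}\ne\mathrm{NP}$ | every constant |

The first row shows that the algorithm of [CMM07] is optimal up to a constant factor. We do not obtain that conclusion from $\mathrm P\neq\mathrm{NP}$ alone. The last row is the previously known bound, here proved without Unique Games. In our instances the advantage is an inverse polynomial fraction of the number of arcs, so the results concern the advantage and not the ordinary ratio for MAS.

Our starting point is the test of Deshpande, Tulsiani and Vishnoi [DTV11]. They represent a label by the coefficient vector of a linear function. A coordinate vector gives a dictator, while a vector with no large coordinate gives a function with nearly Gaussian moments. They suggest this encoding for continuous problems. We apply it to a discrete one, by designing arc weights that see an ordering only through such coefficient vectors.

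#### Other related problems

**Quadratic programming.** Maximizing a quadratic form with zero diagonal over $\{-1,1\}^N$ also has an $O(\log N)$-approximation [CW04]. Tests that read only degree-one Fourier coefficients were used for it and its relatives in [ABHKS05, KO09, KNS10]. The logarithm there comes from Gaussian tails. For orderings it comes from the number of scales, and a different analysis is needed.

**Geometric problems without Unique Games.** In [GRSW16, BRS17], linear tests are combined with smooth Label Cover to prove optimal constant-factor NP-hardness. We need soundness that is exponentially small in the gap. For this we use a signed form of Label Cover, whose projections preserve Euclidean norm exactly on average.

## 2 Preliminaries and Notation

We write $\|\cdot\|$ for the Euclidean norm of a vector (with the counting measure) and for the operator norm of a matrix. Logarithms are to base 2, except for $\ln$.

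### 2.1 Orderings and the Hilbert Matrix

For a skew-symmetric matrix $W$ indexed by a finite set $X$, and an ordering $\prec$ of $X$, let

$$W(\prec)=\sum_{x\prec y}W(x,y),\qquad \mathsf{gain}(W)=\max_{\prec}W(\prec).$$

If $W(x,y)$ is the weight of the arc $xy$ minus the weight of the arc $yx$, then $W(\prec)$ is twice the advantage of $\prec$. Tournaments correspond to matrices with all off-diagonal entries $\pm1$. Reversing an ordering negates its value.

Let $H$ be the $q\times q$ skew-symmetric matrix with $H(s,t)=1/(t-s)$ for $s\ne t$. Hilbert's inequality, with Schur's constant, states that $\|H\|\le\pi$ [HLP52]. For $s\in[q]$, put

$$\varphi(s)=\sqrt q\,\Big(e_s-\frac1q\mathbf 1\Big)\in\mathbb R^q .$$

**Claim 2.1.** $\displaystyle \frac1{q^2}\sum_{s<t}\langle\varphi(s),H\varphi(t)\rangle\ \ge\ \ln q-8.$

**Proof.** Since $\mathbf 1^TH\mathbf 1=0$, we have $\langle\varphi(s),H\varphi(t)\rangle=qH(s,t)-(H\mathbf 1)_s+(H\mathbf 1)_t$. The first term contributes $\frac1q\sum_{d=1}^{q-1}\frac{q-d}{d}\ge\ln q-1$. Each of the other two contributes at most $\|H\mathbf 1\|_1/q\le\pi$ in absolute value. ∎

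### 2.2 Linear Functions of Four-wise Independent Variables

Let $q\le 8^k$ be a power of two. Let $\mathbb F$ be the field of size $8^k$, and fix a map $\mathbb F\to[q]$ whose fibers have equal size. Let $\Omega$ be the set of polynomials of degree at most 3 over $\mathbb F$, so $|\Omega|=2^{12k}$.

For $\omega\in\Omega$ and $a\in\mathbb F$, let $\omega_a\in[q]$ be the image of the value $\omega(a)$. For uniform $\omega$, the variables $\omega_a$ are uniform and four-wise independent. This is the standard construction (see [ABI86]).

For a set of labels $\Sigma\subseteq\mathbb F$, define

$$\Phi(\omega)=\sum_{a\in\Sigma}e_a\otimes\varphi(\omega_a)\ \in\ \mathbb R^{\Sigma\times[q]}.$$

A coefficient vector $b\in\mathbb R^{\Sigma\times[q]}$ describes the function $f_b(\omega)=\langle b,\Phi(\omega)\rangle$. Note that $\mathbb E\,\Phi=0$.

**Claim 2.2.** For every $b$,

$$\mathbb E f_b^2\le\|b\|^2,\qquad \mathbb E f_b^4\le 3\|b\|^4+4q\,\|b\|_\infty^2\|b\|^2 .$$

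**Proof.** Write $f_b=\sum_aZ_a$, where $Z_a=\sqrt q\,\big(b(a,\omega_a)-\frac1q\sum_sb(a,s)\big)$. The $Z_a$ are four-wise independent with mean zero. They satisfy $\mathbb EZ_a^2\le\sum_sb(a,s)^2$ and $|Z_a|\le2\sqrt q\|b\|_\infty$. Both bounds now follow from

$$\mathbb Ef_b^2=\sum_a\mathbb EZ_a^2,\qquad \mathbb Ef_b^4\le3\Big(\sum_a\mathbb EZ_a^2\Big)^2+\sum_a\mathbb EZ_a^4 .\qquad ∎$$

### 2.3 Complexity Assumptions and Parallel Repetition

We write truth values as $\pm1$. We regard every clause of a 3-CNF formula as a constraint on exactly three distinct variables, adding irrelevant variables to short clauses. A formula is *$\varepsilon$-unsatisfiable* if every assignment violates at least an $\varepsilon$ fraction of its clauses.

- **The PCP theorem**, in the form of Dinur [Din07], gives a constant $\varepsilon>0$ and a polynomial time map from formulas with $m$ clauses to formulas with $m(\log m)^{O(1)}$ clauses. Satisfiable formulas stay satisfiable, and the others become $\varepsilon$-unsatisfiable.
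- **ETH** states that 3-SAT with $m$ clauses cannot be decided in time $2^{o(m)}$. This formulation uses the sparsification lemma [IPZ01].
- **Gap-ETH** [Din16, MR17] states that, for some $\varepsilon,c_0>0$, no algorithm running in time $O(2^{c_0n})$ distinguishes satisfiable from $\varepsilon$-unsatisfiable formulas with $n$ clauses.

Our reduction is deterministic. To exclude randomized algorithms, use the randomized versions of these assumptions.

In the *clause–variable game*, one player receives a uniform clause and answers with an assignment satisfying it. The other receives a uniform variable of that clause and answers with a value. They win if their answers agree. This is a projection game, and its value is at most $1-\varepsilon/3$ for an $\varepsilon$-unsatisfiable formula. We use the following form of the parallel repetition theorem of Raz and Rao.

**Theorem 2.3** (Dinur and Steurer [DS14]). If a projection game has value at most $1-\eta$, then its $r$-fold parallel repetition has value at most $(1-\eta^2/16)^r$.

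## 3 Technical Overview

This section is informal. The proofs are in Sections 4 and 5.

### 3.1 A linear test for orderings

The matrix $H$ has bounded norm, yet the natural ordering of $[q]$ gains about $\ln q$ per vertex. Each distance scale $1,2,4,\dots,q$ contributes a constant. An example of this kind shows that the analysis in [CMM07] is tight, and it is also the starting point of [GHMRC11].

To turn it into a test, take $\Omega$ as the vertex set, and give the pair $(\omega,\omega')$ a weight proportional to $\langle\Phi(\omega),(I\otimes H)\Phi(\omega')\rangle$. A dictator ordering sorts the vertices by one coordinate $\omega_a$, and gains about $\ln q$.

The total weight between two sets $S,S'\subseteq\Omega$ depends only on the vectors $\mathbb E[\mathbf 1_S\Phi]$ and $\mathbb E[\mathbf 1_{S'}\Phi]$. These play the role of the coefficient vectors of [DTV11]. Let $S$ have measure $\mu$.

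- If $S$ is determined by one coordinate, its vector has squared norm about $\mu$.
- If the vector has no large entry, the corresponding linear function has a nearly Gaussian fourth moment. It then cannot concentrate on $S$, and the squared norm is roughly at most $\mu^{3/2}$.

In the second case, the intervals of measure $2^{-j}$ in an ordering contribute only $2^{-\Omega(j)}$ in total. The argument uses only four moments, which is why the small space $\Omega$ can replace the long code $[q]^\Sigma$.

### 3.2 Label Cover with norm-preserving projections

In [DTV11], coefficient vectors at different vertices are compared through permutations, which preserve norms. An ordinary Label Cover projection can increase norms by a large factor, and this would destroy the geometric decay above.

In Section 4 we attach signs to the projections of a repeated game, so that they preserve norms exactly on average. This is an exact variant of the covering property of Khot and Safra [KS13], in which a random parity on a random sub-question is nearly uniform.

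We also forget the order of the $k$ repeated questions. This cannot help the players, and it reduces the size from $n^k$ to about $\binom{n+k}{k}$. Unordered questions are used for the same purpose in birthday repetition [MR17].

### 3.3 Combining the tests

The final instance has one copy of $\Omega$, called a *cloud*, for each question. An ordering may interleave the clouds arbitrarily. Bisecting the whole ordering would charge us for scales that merely separate one cloud from another, and this could cost the entire logarithm.

We therefore expand each cloud in the Haar basis of its *own* induced ordering. The interleaving of two clouds then enters only through a matrix whose row and column sums are at most 1 at each pair of scales. The estimate is in the spirit of Young's bound for Stieltjes integrals [You36].

The small coefficients contribute $O(1)$. The large coefficients define a randomized labeling, so their contribution is negligible when $q$ is a small power of the inverse soundness.

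## 4 A Norm-Preserving Label Cover Problem

Fix a formula with $n$ clauses and an integer $k$. Sample pairs $(c_1,u_1),\dots,(c_k,u_k)$ independently as follows. First choose a uniform clause $c_j$.

- With probability $1/4$, call $j$ *open*, and let $u_j$ be a uniform variable of $c_j$.
- With probability $3/4$, call $j$ *closed*, and let $u_j=(c_j,T_j)$. Here $T_j$ is a nonempty set of variables of $c_j$. Each of the three singletons has probability $1/9$, and each of the four larger sets has probability $1/6$.

Let $v$ be the multiset $\{c_1,\dots,c_k\}$, and let $u$ be the multiset $\{u_1,\dots,u_k\}$.

The label set $\Sigma_v$ consists of the assignments to the variables of $v$ that satisfy all its clauses. It has at most $8^k$ elements and may be empty. The label set $\Sigma_u$ consists of all assignments to the variables that occur as open elements of $u$.

For a pair $(v,u)$ of positive probability and $a\in\Sigma_v$, write $a|_u\in\Sigma_u$ for the restriction of $a$. Define a linear map $P_{vu}:\mathbb R^{\Sigma_v}\to\mathbb R^{\Sigma_u}$ by

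$$P_{vu}\,e_a=\Big(\prod_{j\text{ closed}}\ \prod_{i\in T_j}a_i\Big)\,e_{a|_u}.$$

This map depends only on the two multisets.

Each pair $(c_j,u_j)$ takes one of $10n$ values. We can therefore compute the joint distribution of $(v,u)$ by listing the multisets of $k$ such pairs with their multinomial probabilities. This takes time $2^{O(k\log(2+n/k))}$.

The following three claims are all that we use about the construction.

**Claim 4.1** (Isometry). For every $v$ and every $b\in\mathbb R^{\Sigma_v}$, we have $\mathbb E_{u|v}\|P_{vu}b\|^2=\|b\|^2$.

**Proof.** Condition on the tuple $(c_1,\dots,c_k)$. Take $a,a'\in\Sigma_v$, and put $d_i=a_ia'_i$ and $d^T=\prod_{i\in T}d_i$. The inner product $\langle P_{vu}e_a,P_{vu}e_{a'}\rangle$ is a product of $k$ independent factors. The $j$th factor is $(1+d_{u_j})/2$ if $j$ is open, and $d^{T_j}$ if $j$ is closed.

With $i$ ranging over the variables of $c_j$ and $T$ over the sets of these variables, the expectation of that factor is

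$$\frac1{12}\sum_i\frac{1+d_i}2+\frac1{12}\sum_id_i+\frac18\sum_{|T|\ge2}d^T\ =\ \frac18\sum_Td^T\ =\ \prod_i\frac{1+d_i}2 .$$

This is 1 if $a$ and $a'$ agree on $c_j$, and 0 otherwise. So the expected inner product is 1 if $a=a'$ and 0 otherwise. ∎

**Claim 4.2** (Completeness). If the formula is satisfiable, there are labels $\ell(v)\in\Sigma_v$ and unit vectors $g_u\in\mathbb R^{\Sigma_u}$ such that $P_{vu}e_{\ell(v)}=g_u$ for every pair $(v,u)$ of positive probability.

**Proof.** Let $\ell(v)$ be the restriction of a fixed satisfying assignment. Both $\ell(v)|_u$ and the sign in the definition of $P_{vu}$ are then determined by $u$. ∎

**Claim 4.3** (Soundness). Suppose the formula is $\varepsilon$-unsatisfiable. For each $v$, let $p_v$ be a nonnegative vector on $\Sigma_v$ with sum at most 1. Define $\bar p_u(i)=\mathbb E_{v|u}\sum_{a:\,a|_u=i}p_v(a)$ for $i\in\Sigma_u$. Then

$$\mathbb E_u\|\bar p_u\|^2\ \le\ \delta:=(1-\varepsilon^2/576)^k .$$

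**Proof.** Let a player who knows $v$ sample $a$ from $p_v$, and let a player who knows $u$ sample $i$ from $\bar p_u$. With the remaining probability a player gives up. The probability that both answer and $a|_u=i$ is exactly $\mathbb E_u\|\bar p_u\|^2$.

Condition on the set $O$ of open coordinates and on the pairs $(c_j,u_j)$ for $j\notin O$. The remaining pairs are independent questions of the clause–variable game. The first player can compute $v$ from its questions, and the second can compute $u$ from its questions. Whenever $a|_u=i$, their answers win all $|O|$ games.

By Theorem 2.3, the conditional probability of this is at most $(1-\varepsilon^2/144)^{|O|}$. Averaging over $|O|\sim\mathrm{Bin}(k,1/4)$ gives $\delta$. ∎

## 5 Hardness of MAS-Advantage

### 5.1 Reduction from Label Cover

Let $q$ be the largest power of two that is at most $\delta^{-1/4}$. Then $q\le 8^k$. Identify each $\Sigma_v$ with a subset of $\mathbb F$, and let $\Phi_v$ be the corresponding map from Section 2.2.

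Sample a triple $(u,v,w)$ by choosing $u$, and then choosing $v$ and $w$ independently from the conditional distribution given $u$. For $b\in\mathbb R^{\Sigma_v\times[q]}$ and $b'\in\mathbb R^{\Sigma_w\times[q]}$, write

$$[b,b']_u=\big\langle(P_{vu}\otimes I)\,b,\ (P_{wu}\otimes H)\,b'\big\rangle .$$

Since $H$ is skew-symmetric, $[b,b']_u=-[b',b]_u$. Applying Claim 4.1 separately for each $s\in[q]$ gives

$$\mathbb E_{u|v}\|(P_{vu}\otimes I)b\|^2=\|b\|^2. \tag{1}$$

The vertex set $X$ consists of all pairs $(v,\omega)$ with $\omega\in\Omega$. The *cloud* of $v$ is $\{v\}\times\Omega$. We output the matrix

$$W\big((v,\omega),(w,\omega')\big)=\frac1{|\Omega|^2}\sum_u\Pr[u,v,w]\cdot\big[\Phi_v(\omega),\Phi_w(\omega')\big]_u .$$

It is rational and skew-symmetric. We have $\|\Phi_v(\omega)\|^2\le8^kq$ and $\|P_{vu}\|^2\le8^k$, so its entries are at most $\pi\,64^kq/2^{24k}\le1$ in absolute value.

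#### Completeness

**Claim 5.1.** If the formula is satisfiable, then $\mathsf{gain}(W)\ge\ln q-8$.

**Proof.** Take $\ell$ and $g_u$ from Claim 4.2, and let $X_s=\{(v,\omega):\omega_{\ell(v)}=s\}$. List the sets $X_1,\dots,X_q$ in this order. Inside each $X_s$, choose an ordering whose internal contribution is nonnegative. This is possible because reversal negates that contribution.

By pairwise independence,

$$\mathbb E_\omega\big[\mathbf 1_{\{\omega_{\ell(v)}=s\}}\Phi_v(\omega)\big]=\tfrac1q\,e_{\ell(v)}\otimes\varphi(s).$$

Therefore

$$\sum_{x\in X_s,\ y\in X_t}W(x,y)=\frac1{q^2}\,\mathbb E_u\big\langle g_u\otimes\varphi(s),\,g_u\otimes H\varphi(t)\big\rangle=\frac1{q^2}\langle\varphi(s),H\varphi(t)\rangle .$$

Sum over $s<t$ and apply Claim 2.1. ∎

#### Soundness

Assume that the formula is $\varepsilon$-unsatisfiable, and fix an ordering $\prec$ of $X$. Let $\mathrm{sgn}(x,y)$ be $1$ if $x\prec y$, be $-1$ if $y\prec x$, and be $0$ if $x=y$. Then

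$$2W(\prec)=\mathbb E_{u,v,w}\,\mathbb E_{\omega,\omega'}\Big[\mathrm{sgn}\big((v,\omega),(w,\omega')\big)\,\big[\Phi_v(\omega),\Phi_w(\omega')\big]_u\Big]. \tag{2}$$

Put $L=12k$, so that every cloud has $2^L$ vertices. For $0\le j<L$, let $\mathcal D_j(v)$ be the partition of the cloud of $v$ into $2^j$ equal intervals of its induced ordering.

For $I\in\mathcal D_j(v)$, let $h_I$ be $1$ on the first half of $I$, be $-1$ on the second half, and be $0$ on the rest of the cloud. The *coefficient vector* of $I$ is

$$b_I=\mathbb E_\omega[h_I(\omega)\Phi_v(\omega)].$$

The functions $h_I$ form an orthogonal basis of the mean-zero functions on the cloud, and $\mathbb Eh_I^2=2^{-j}$. Since $\mathbb E\,\Phi_v=0$, it follows that

$$\Phi_v=\sum_{j<L}\ \sum_{I\in\mathcal D_j(v)}2^jh_I\,b_I .$$

For intervals $I$ in the cloud of $v$ and $J$ in the cloud of $w$, define

$$K(I,J)=\mathbb E_{x\in I,\ y\in J}\big[\mathrm{sgn}(x,y)\,h_I(x)h_J(y)\big].$$

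The case $v=w$ is allowed. Substituting the expansion into (2) gives

$$2W(\prec)=\sum_{j,j'<L}\mathbb E_{u,v,w}\sum_{I\in\mathcal D_j(v)}\ \sum_{J\in\mathcal D_{j'}(w)}K(I,J)\,[b_I,b_J]_u . \tag{3}$$

The interleaving of the clouds now appears only in $K$, which the next claim controls.

**Claim 5.2.** For all $v,w,j,j'$, the matrix $(|K(I,J)|)$ with $I\in\mathcal D_j(v)$ and $J\in\mathcal D_{j'}(w)$ has all row and column sums at most 1. In particular, its operator norm is at most 1.

**Proof.** Fix $I$, and let $\psi(y)=\mathbb E_{x\in I}[\mathrm{sgn}(x,y)h_I(x)]$. As $y$ moves through $X$ in the order $\prec$, the function $\psi$ starts from 0, rises monotonically to at most 1, and falls monotonically back to 0. So its total variation is at most 2.

The number $K(I,J)$ is half the difference between the averages of $\psi$ on the two halves of $J$. Hence $|K(I,J)|\le\frac12(\max_J\psi-\min_J\psi)$. The intervals of $\mathcal D_{j'}(w)$ follow one another in the order $\prec$, so these oscillations sum to at most 2. This bounds the row sums.

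The column sums are bounded in the same way, since $K(J,I)=-K(I,J)$. The norm bound is the Schur test. ∎

Write $b_I=b_I^{\rm sm}+b_I^{\rm lg}$, where $b_I^{\rm sm}$ keeps the entries of absolute value at most $1/q$ and $b_I^{\rm lg}$ keeps the others.

**Claim 5.3.** For every $v$ and $j$, with all sums over $I\in\mathcal D_j(v)$:

1. $\sum_I\|b_I\|^2\le1$.
2. $\sum_I\|b_I^{\rm lg}\|_1\le q$.
3. $\sum_I\|b_I^{\rm sm}\|^2\le\lambda_j:=3\cdot2^{-j/2}+2q^{-1/3}$.

**Proof.** Let $\mu=2^{-j}$ be the measure of $I$ in its cloud. By Cauchy–Schwarz and Claim 2.2,

$$\|b_I\|^2=\mathbb E[h_If_{b_I}]\le\mu^{1/2}\|b_I\|.$$

So $\|b_I\|^2\le\mu$, which gives part 1. Part 2 follows because $\|b_I^{\rm lg}\|_1\le q\|b_I\|^2$.

For part 3, let $b=b_I^{\rm sm}$ and $t=\|b\|^2$. Then $t=\langle b,b_I\rangle=\mathbb E[h_If_b]$. Hölder's inequality and Claim 2.2, with $\|b\|_\infty\le1/q$, give

$$t^4\le\mu^3\,\mathbb Ef_b^4\le\mu^3\,(3t^2+4t/q).$$

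Hence either $t^4\le6\mu^3t^2$ or $t^4\le8\mu^3t/q$. In both cases $t\le3\mu^{3/2}+2\mu q^{-1/3}$. Summing over the $1/\mu$ intervals proves part 3. ∎

We split each term of (3) using

$$[b_I,b_J]_u=[b_I^{\rm sm},b_J^{\rm sm}]_u+[b_I^{\rm lg},b_J]_u+[b_I^{\rm sm},b_J^{\rm lg}]_u. \tag{4}$$

Claims 5.4 and 5.5 bound these terms for fixed levels $j,j'$. In both, $I$ ranges over $\mathcal D_j(v)$ and $J$ over $\mathcal D_{j'}(w)$.

**Claim 5.4.** $\displaystyle \mathbb E_{u,v,w}\Big|\sum_{I,J}K(I,J)\,[b_I^{\rm sm},b_J^{\rm sm}]_u\Big|\le\pi\sqrt{\lambda_j\lambda_{j'}}.$

**Proof.** For fixed $(u,v,w)$, Claim 5.2 and $\|H\|\le\pi$ bound the absolute value by

$$\pi\Big(\sum_I\|(P_{vu}\otimes I)b_I^{\rm sm}\|^2\Big)^{1/2}\Big(\sum_J\|(P_{wu}\otimes I)b_J^{\rm sm}\|^2\Big)^{1/2}.$$

Take expectations and apply Cauchy–Schwarz. The vectors $b_I^{\rm sm}$ and $b_J^{\rm sm}$ do not depend on $u$. So (1) and Claim 5.3 bound the expectations of the two sums by $\lambda_j$ and $\lambda_{j'}$. ∎

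The next claim is the only place where we use that the formula is far from satisfiable.

**Claim 5.5.** For every $w$ and $J\in\mathcal D_{j'}(w)$, let $d_J\in\mathbb R^{\Sigma_w\times[q]}$ be a vector. Suppose that $\sum_J\|d_J\|^2\le1$ for every $w$. Then

$$\mathbb E_{u,v,w}\Big|\sum_{I,J}K(I,J)\,[b_I^{\rm lg},d_J]_u\Big|\le\pi q\sqrt\delta .$$

**Proof.** For $a\in\Sigma_v$ and $i\in\Sigma_u$, define

$$p_v(a)=\frac1q\sum_I\sum_{s\in[q]}|b_I^{\rm lg}(a,s)|,\qquad R_{wu}(i)=\max_{J,\,s}\Big|\big((P_{wu}\otimes H)d_J\big)(i,s)\Big| .$$

By Claim 5.3, the entries of $p_v$ sum to at most 1. Also $\|R_{wu}\|^2\le\pi^2\sum_J\|(P_{wu}\otimes I)d_J\|^2$, so (1) gives

$$\mathbb E_{u,w}\|R_{wu}\|^2\le\pi^2 .$$

Since $P_{vu}e_a=\pm e_{a|_u}$, for all $I$ and $J$ we have

$$\big|[b_I^{\rm lg},d_J]_u\big|\le\sum_{a,s}|b_I^{\rm lg}(a,s)|\,R_{wu}(a|_u).$$

The right side does not depend on $J$. Multiply by $|K(I,J)|$, sum over $J$ using Claim 5.2, and then sum over $I$. This gives

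$$\Big|\sum_{I,J}K(I,J)\,[b_I^{\rm lg},d_J]_u\Big|\le q\sum_ap_v(a)\,R_{wu}(a|_u).$$

Given $u$, the vertices $v$ and $w$ are independent. So the expectation of the right side equals $q\,\mathbb E_{u,w}\langle\bar p_u,R_{wu}\rangle$. By Cauchy–Schwarz and Claim 4.3, this is at most $q\cdot\sqrt\delta\cdot\pi$. ∎

These estimates give the soundness of the reduction.

**Lemma 5.6.** If the formula is $\varepsilon$-unsatisfiable and $k$ is sufficiently large in terms of $\varepsilon$, then $\mathsf{gain}(W)\le228$.

**Proof.** Substitute (4) into (3). Claim 5.4 bounds the first term. Claim 5.5 with $d_J=b_J$ bounds the second.

For the third term, observe that $K(I,J)[b_I^{\rm sm},b_J^{\rm lg}]_u=K(J,I)[b_J^{\rm lg},b_I^{\rm sm}]_u$, and that $v$ and $w$ are exchangeable. So Claim 5.5 applies again, with the two levels interchanged. In both applications its hypothesis holds by part 1 of Claim 5.3. We obtain

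$$2W(\prec)\le\pi\Big(\sum_{j<L}\sqrt{\lambda_j}\Big)^2+2\pi L^2q\sqrt\delta .$$

Now $L=12k$, while $q$ and $1/\delta$ grow exponentially with $k$. For large $k$, therefore,

$$\sum_{j<L}\sqrt{\lambda_j}\le\frac{\sqrt3}{1-2^{-1/4}}+\sqrt2\,Lq^{-1/6}\le12,\qquad \pi L^2q\sqrt\delta\le\pi L^2\delta^{1/4}\le1 .$$

Thus $W(\prec)\le72\pi+1\le228$ for every ordering $\prec$. ∎

### 5.2 Choosing the Parameters

The matrix $W$ has between $2^{12k}$ and $2^{12k}\binom{n+k}{k}$ rows, and it can be computed in time $2^{O(k\log(2+n/k))}$. Our choice of $q$ gives $\ln q\ge\varepsilon^2k/2304-1$.

Lemma A.1 converts $W$ into a tournament $T$ of polynomially related size, together with an integer $M$, such that $|\mathsf{gain}(T)/M^2-\mathsf{gain}(W)|\le1$. Taking $B=229M^2$ and combining Claim 5.1 with Lemma 5.6, we arrive at our main theorem.

**Theorem 5.7.** For every $\varepsilon>0$ there are constants $c,k_0>0$ and a deterministic algorithm with the following property. Given a 3-CNF formula with $n$ clauses and an integer $k\ge k_0$, it runs in time $2^{O(k\log(2+n/k))}$. It outputs a number $B>0$ and a tournament $T$ on $N$ vertices, where $k\le\log N\le O(k\log(2+n/k))$, such that

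$$\begin{aligned}\text{the formula is satisfiable}&\implies\mathsf{gain}(T)\ge ck\cdot B,\\ \text{the formula is $\varepsilon$-unsatisfiable}&\implies\mathsf{gain}(T)\le B .\end{aligned}$$

**Corollary 5.8.** On $N$-vertex tournaments, no polynomial time algorithm approximates MAS-Advantage within a factor of

1. $o(\log N)$, assuming Gap-ETH;
2. $o(\log N/\log\log\log N)$, assuming ETH;
3. $(\log N)^{1-\gamma}$ for any constant $\gamma\in(0,1)$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}(n)})$;
4. any constant, unless $\mathrm P=\mathrm{NP}$.

This holds even for algorithms that only estimate the optimal value.

**Proof.** An algorithm whose ratio on $T$ is less than $ck$ distinguishes the two cases of Theorem 5.7. The total running time is $2^{O(k\log(2+n/k))}$, where the hidden constant depends on the algorithm but not on $k$.

For part 1, take $k=\lceil\beta n\rceil$ for a small constant $\beta>0$. Then $\log N=\Theta(n)$, so a ratio of $o(\log N)$ is less than $ck$ for large $n$. The running time is $2^{O(\beta\log(2+1/\beta))n}$. This is below $2^{c_0n}$ when $\beta$ is small enough.

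For part 2, start with a formula with $m$ clauses and apply the PCP theorem, so that $n\le m(\log m)^{O(1)}$. Take $k=\lceil m/\log m\rceil$. Then $k\le\log N\le O(k\log\log m)$, and hence $\log\log\log N=\Theta(\log\log m)$. So the ratio is $o(k)$, and the running time is $2^{o(m)}$.

For part 3, apply the PCP theorem and take $k=\lceil(\log n)^{2/\gamma}\rceil$. Then $\log N=O(k^{1+\gamma/2})$, so $(\log N)^{1-\gamma}=o(k)$. The running time is quasi-polynomial.

For part 4, apply the PCP theorem and take $k$ to be a large constant. ∎

## A From Weighted Graphs to Tournaments

We remove the weights by replacing each vertex with a large class and joining the classes quasirandomly. The method follows Alon [Alo06].

**Lemma A.1.** Let $W$ be a rational skew-symmetric $N\times N$ matrix with entries in $[-1,1]$, where $N$ is sufficiently large. In polynomial time one can compute an integer $M\le2N^8$ and a tournament $T$ on $NM$ vertices such that

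$$|\mathsf{gain}(T)/M^2-\mathsf{gain}(W)|\le1 .$$

**Proof.** Let $Q=2^t$ and $M$ be the smallest powers of two that are at least $N^2$ and $N^8$, respectively. Let $\mathbb K$ be the field of size $M$, with a fixed numbering of its elements. Fix a surjective $\mathbb F_2$-linear map $\rho:\mathbb K\to\mathbb F_2^t$.

For every nontrivial character $\chi$ of $\mathbb F_2^t$, the matrix $A_\chi=(\chi(\rho(ij)))_{i,j\in\mathbb K}$ has $\pm1$ entries and orthogonal rows. So $\|A_\chi\|=\sqrt M$.

*Construction.* For $x<y$ in $[N]$, choose $g_{xy}:\mathbb F_2^t\to\{-1,1\}$ whose mean $W'(x,y)$ is within $1/Q$ of $W(x,y)$. Extend $W'$ skew-symmetrically. Then

$$|\mathsf{gain}(W')-\mathsf{gain}(W)|\le N^2/(2Q)\le1/2 .$$

The vertex set of $T$ is $[N]\times\mathbb K$. Fix one nontrivial character $\chi_0$, and set

$$T((x,i),(y,j))=g_{xy}(\rho(ij))\quad(x<y),\qquad T((x,i),(x,j))=A_{\chi_0}(i,j)\quad(i<j).$$

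Extend $T$ skew-symmetrically. Write $T=\widetilde W+E$, where $\widetilde W((x,i),(y,j))=W'(x,y)$.

*The main term.* We have $\mathsf{gain}(\widetilde W)=M^2\,\mathsf{gain}(W')$. For the lower bound, keep each class contiguous. For the upper bound, take any ordering $\prec$ and choose a uniform representative from each class. The induced ordering of $[N]$ has expected value $\widetilde W(\prec)/M^2$.

*The error term.* The block of $E$ indexed by $x<y$ is $\sum_{\chi\ne1}\widehat{g_{xy}}(\chi)A_\chi$. By Parseval and Cauchy–Schwarz, its norm is at most $\sqrt{QM}$.

A diagonal block is $U-U^T$, where $U$ is the strict upper triangle of $A_{\chi_0}$. Recursive bisection writes $U$ as a sum of $\log M$ matrices. Each of them consists of submatrices of $A_{\chi_0}$ on disjoint rows and disjoint columns, so $\|U\|\le\sqrt M\log M$. Therefore

$$\|E\|\le N\sqrt{QM}+2\sqrt M\log M .$$

Now bisect an arbitrary ordering $\prec$ recursively. Two sibling intervals $S,S'$ contribute $\mathbf 1_S^TE\mathbf 1_{S'}$ to $E(\prec)$, which is at most $\|E\|(|S|+|S'|)/2$ in absolute value. There are $\lceil\log(NM)\rceil$ levels, so

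$$\frac{|E(\prec)|}{M^2}\le\frac{\|E\|\,NM\,\lceil\log(NM)\rceil}{M^2}=O\Big(\frac{\log N}N\Big)\le\frac12 .$$

Adding this to the rounding error proves the lemma. ∎
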